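\documentclass[reqno]{amsart}
\usepackage{amssymb,esint}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\DeclareMathOperator{\D}{div}
\DeclareMathOperator{\Supp}{supp}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ep}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\e}{\mathbf{e}}
\numberwithin{equation}{section}

\begin{document}

\title[Exact threshold and typical nonuniqueness]{Almost smooth solutions of the linear Sobolev transport: the exact uniqueness threshold and typical nonuniqueness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine when the transport equation on $\TT^d$ with a divergence-free field in $L^r_tW^{1,q}$ has at most one weak solution in $L^s_tC^k$. For all $d\ge2$, $k>0$ and $1\le q,r,s\le\infty$, this holds for every such field exactly when $\frac1r+\frac{d-1}{(d+k)qs}\le1$. Otherwise uniqueness fails for a residual and prevalent set of fields, each of which has solutions close to any prescribed mass-conserving evolution. For $r=1$ the typical failure persists for densities that lie in all $L^s_tC^k$, $s<\infty$, and for velocity spaces arbitrarily close to the Lipschitz class.
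\end{abstract}

\maketitle

\section{Introduction}

Let $d\ge2$. This paper concerns the Cauchy problem
\begin{equation}\label{eq:TE}
\p_t\rho+u\cdot\nabla\rho=0,\qquad \rho|_{t=0}=\rho_0
\end{equation}
on $[0,1]\times\TT^d$, where $u$ is prescribed and $\D u=0$. A \emph{weak solution} is a function with $\rho,\rho u\in L^1_{t,x}$ such that
\[
\int_0^1\!\!\int_{\TT^d}\rho\,(\p_t\varphi+u\cdot\nabla\varphi)\,dx\,dt=-\int_{\TT^d}\rho_0\varphi(0)\,dx
\quad\text{for all }\varphi\in C_c^\infty([0,1)\times\TT^d).
\]
It is continuous in time as a distribution, which gives a meaning to $\rho(1)$. Bounded solutions are well understood.

\begin{theorem}[DiPerna--Lions \cite{DL}]\label{thm:DL}
Let $u\in L^1_tW^{1,1}$ be divergence-free and $\rho_0\in L^\infty$. Then \eqref{eq:TE} has a unique bounded weak solution. It belongs to $C_tL^1$, and each $\rho(t)$ has the same distribution function as $\rho_0$.
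\end{theorem}

Cheskidov and Luo \cite{CL} showed that smoothness in space cannot replace boundedness in time. They constructed a field that lies in $L^1_tW^{1,q}$ for all $q<\infty$ and has nonunique solutions in $\bigcap_{n}L^n_tC^n$. We determine exactly where this phenomenon stops, and we show that wherever it occurs it is the rule.

A Borel subset $V$ of a Banach space $U$ is \emph{prevalent} if there is a compactly supported random element $w$ of $U$ such that, for every $u\in U$, almost surely $u+w\in V$ \cite{HSY}. A property is \emph{typical} if it holds on a set that is both a dense $G_\delta$ and prevalent.

We call $u$ \emph{flexible} in a space $Y$ of densities if the following holds. For every $\widetilde\rho\in C^\infty([0,1]\times\TT^d)$ with time-independent mean, every $Y$-neighborhood of $\widetilde\rho$ contains a weak solution $\rho$ of \eqref{eq:TE} with
\[
\rho(0)=\widetilde\rho(0),\qquad \rho(1)=\widetilde\rho(1),\qquad \Supp_t\rho\subset\Supp_t\widetilde\rho .
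\]
Such a field carries any smooth datum to any smooth target with the same mean. In particular, uniqueness fails for every smooth datum.

\begin{theorem}\label{thm:main}
Let $d\ge2$, $k\in(0,\infty)$ and $1\le q,r,s\le\infty$, and let $U$ be the space of divergence-free fields in $L^r_tW^{1,q}$.
\begin{enumerate}
\item If
\begin{equation}\label{eq:range}
\frac1r+\frac{d-1}{(d+k)\,q\,s}\le1,
\end{equation}
then for every $u\in U$ and every datum, \eqref{eq:TE} has at most one weak solution in $L^s_tC^k$.
\item If \eqref{eq:range} fails, then the typical $u\in U$ is flexible in $L^s_tC^k$.
\end{enumerate}
\end{theorem}

For $r=1$ the second part holds in much smaller spaces. A \emph{shear} in direction $j$ is a field $f\e_j$ with $f$ independent of $x_j$.

\begin{theorem}\label{thm:X}
Let $X$ be a Banach space of divergence-free fields, continuously embedded in $L^1(\TT^d)$. Assume that
\begin{enumerate}
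\item $\|\nu*W\|_X\le\|W\|_X$ for all $W\in X$ and all probability measures $\nu$;
\item for all $j\le d$ and $\sigma\in\NN$, $X$ contains a $\sigma^{-1}$-periodic shear in direction $j$ that is not Lipschitz.
\end{enumerate}
Then the typical $u\in L^1_tX$ is flexible in $\bigcap_{n}L^n_tC^n$.
\end{theorem}

\begin{remark}\hfill
\begin{enumerate}
\item One may take for $X$ the divergence-free fields with exponentially integrable gradient. These lie in every $W^{1,q}$, $q<\infty$, so Theorem~\ref{thm:X} contains Theorems 1.2 and 1.3 of \cite{CL}. There the field is built for one profile $\widetilde\rho$ and one accuracy. Here almost every field serves all of them.
\item One may also take any class $C^\omega$ with $\omega$ a concave modulus and $\omega(h)/h\to\infty$ as $h\to0$, including the log-Lipschitz class. The Lipschitz class itself is excluded by Theorem~\ref{thm:main} with $q=\infty$. We do not claim that assumption (2) is necessary for an arbitrary $X$.
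\end{enumerate}
\end{remark}

\subsection{Background and comparison}
The known results for $u\in L^r_tW^{1,q}$ are as follows.
\begin{enumerate}
\item \emph{Densities bounded in time.} Modena and Sz\'ekelyhidi \cite{MS} gave the first Sobolev counterexamples. For nonnegative $\rho\in L^\infty_tL^p$ the threshold is $\frac1q+\frac{d-1}{dp}=1$, by \cite{BCD,BCK}. Colombo and Sorella \cite{CS} and Huysmans \cite{Hu} recently extended the uniqueness side to signed solutions.
\item \emph{Uniqueness for unbounded densities.} Huysmans \cite{Hu} also treats $\rho\in L^s_tL^p$ when $\frac1r+\frac{d-1}{ds}\le1$. To our knowledge this is the best previous condition for $L^s_tC^k$. In \eqref{eq:range} its denominator $d$ becomes $(d+k)q$.
\item \emph{Nonuniqueness for unbounded densities.} Wu \cite{Wu} quantified the constructions of \cite{CL1,CL}. Optimizing the auxiliary exponents in \cite[Theorem 1.2]{Wu} gives one counterexample whenever \eqref{eq:range} fails, provided $k$ is an integer and $(k+1)s<r'$. No matching uniqueness theorem was known.
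\item \emph{Genericity.} For densities bounded in time, Lions \cite{Li} and Cianfrocca and Modena \cite{CM} proved that \emph{uniqueness} is Baire generic among integrable fields. In \cite{CM} Sobolev counterexamples are shown to be dense.
\end{enumerate}
The main new contributions are thus the uniqueness theorem up to and including the critical surface, and the typicality of flexible fields.

\subsection{Strategy of the proof}
For flexibility we use the perturbation of \cite{CL}: Mikado blocks \cite{DS,MS}, concentration in time, and a temporal corrector. We apply it only at zero background velocity. After a random shift in time, any given background contributes a small error with high probability. This yields prevalence, and the field stays fixed during the iteration.

For uniqueness we transport a test function by a regularized field, and make it constant on the trajectories that are strained too much. Test functions that are Lipschitz along good trajectories go back to Caravenna and Crippa \cite{CC}. Regularization at a density-dependent scale, and a stopping argument that gains one dimension, appear in \cite{Hu}. Our Lemmas~\ref{lem:strain} and~\ref{lem:flat} are variants of that argument.

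Two further steps give the sharp exponent. A Lipschitz truncation at a time-dependent level gives the factor $q$. The factor $d+k$ comes from discarding every trajectory that meets a point where $|\rho|\gg\|\rho\|_{C^k}^{d/(d+k)}$. Near such a point there is a lump of large mass. Creating the lump costs flux $\int|\rho u|$, and moving the fluid through it costs flux or strain, so few trajectories are lost.

\subsection*{Organization}
Section~\ref{sec:main} deduces the flexibility results from a main proposition, which is proved in Section~\ref{sec:blocks}. Sections~\ref{sec:uniq} and~\ref{sec:bad} prove uniqueness. Section~\ref{sec:diff} adds diffusion, and Appendix~\ref{sec:tools} collects standard tools.

\section{The main proposition and proof of flexibility}\label{sec:main}

\subsection{Notations}
We write $\|\cdot\|_p$ for norms in space, $f_B$ for the average of $f$ on $B$, and $x_j'$ for $x$ with the $j$th coordinate removed. Two settings are treated together.
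\begin{itemize}
\item[(A)] Condition \eqref{eq:range} fails, so $q,r,s<\infty$. Here $X$ is the divergence-free part of $W^{1,q}$, and $Y_n=L^s_tC^k$ for all $n$.
\item[(B)] $X$ is as in Theorem~\ref{thm:X}, $r=1$, and $Y_n=L^n_tC^n$.
\end{itemize}
In both, $U=L^r_tX$ and $Y=\bigcap_nY_n$. The norms of $Y_n$ increase with $n$ and dominate that of $L^1_tL^\infty$.

\subsection{Continuity-defect equation}
A perturbation $\theta$ replaces a defect field $R$ by $R'$ if
\begin{equation}\label{eq:defect}
\p_t\theta+\D(\theta u+R)=\D R'.
\end{equation}

\begin{proposition}\label{prop:main}
There is $M=M(d)$ with the following property. Let $R\in C_c^\infty((0,1)\times\TT^d;\RR^d)$, $n\in\NN$ and $\ep>0$. Then there are a smooth field $w\in U$, $1$-periodic in time, and smooth $\theta,R'$ with temporal supports in $\Supp_tR$, such that \eqref{eq:defect} holds with $u=w$ and
\[
\|w\|_U+\|\theta\|_{Y_n}+\|R'\|_{L^1_{t,x}}\le\ep,\qquad \|\theta w\|_{L^1_{t,x}}\le M\|R\|_{L^1_{t,x}}+\ep .
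\]
\end{proposition}

Let $V(R,n)$ be the set of $u\in U$ for which \eqref{eq:defect} has a solution $\theta\in C_c^\infty((0,1)\times\TT^d)$, $R'\in L^1_{t,x}$, both supported at times within $1/n$ of $\Supp_tR$, such that
\begin{equation}\label{eq:V}
\|\theta\|_{Y_n}<\tfrac1n,\qquad \|R'\|_{L^1_{t,x}}<\tfrac1n,\qquad \|\theta u\|_{L^1_{t,x}}<M\|R\|_{L^1_{t,x}}+\tfrac1n .
\end{equation}

\begin{lemma}\label{lem:prev}
The set $V(R,n)$ is open and prevalent in $U$.
\end{lemma}

\begin{proof}
If $u$ is changed to a nearby $u'$, keep $\theta$ and add $\theta(u'-u)$ to $R'$. This proves openness.

Let $T_h$ denote translation by $h$ in time. Choose $h_0<1/n$ such that, for $0\le h\le h_0$, the field $T_hR$ is compactly supported in $(0,1)\times\TT^d$ and $\|T_hR-R\|_{L^1_{t,x}}<\frac1{2n}$. Let $(w_i,\theta_i,R_i')$ be given by Proposition~\ref{prop:main} with $\ep=2^{-i}$. Let $h_i$ be independent and uniform on $[0,h_0]$, and put
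\[
w=\sum_{i\ge1}T_{h_i}w_i .
\]
The law of $w$ has compact support, since $w$ depends continuously on $(h_i)\in[0,h_0]^{\NN}$.

Fix $u\in U$. The field $z_i=u+w-T_{h_i}w_i$ is independent of $h_i$ and uniformly bounded in $L^1_{t,x}$. Averaging first in $h_i$ gives
\[
\mathbb E\,\|(T_{h_i}\theta_i)z_i\|_{L^1_{t,x}}\le h_0^{-1}\|\theta_i\|_{L^1_tL^\infty}\,\mathbb E\,\|z_i\|_{L^1_{t,x}}\longrightarrow0 .
\]
Now $\theta=T_{h_i}\theta_i$ solves \eqref{eq:defect} for the field $u+w$, with $R'=T_{h_i}R_i'+\theta z_i+R-T_{h_i}R$. It satisfies \eqref{eq:V} with probability tending to one as $i\to\infty$. Hence $u+w\in V(R,n)$ almost surely.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}(2) and Theorem \ref{thm:X}}\label{sec:iter}
Choose a countable set $\mathcal D\subset C_c^\infty((0,1)\times\TT^d;\RR^d)$ such that, for each open $O\subset(0,1)$, its elements supported in $O\times\TT^d$ are dense in $L^1(O\times\TT^d)$. It suffices to arrange this for finite unions of rational intervals. Put
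\[
V=\bigcap_{R\in\mathcal D,\ n\in\NN}V(R,n).
\]
Countable intersections of prevalent sets are prevalent, and prevalent sets are dense \cite{HSY}. So $V$ is a prevalent dense $G_\delta$. We show that each $u\in V$ is flexible in $Y$.

Given $\widetilde\rho$ and $N\in\NN$, let $O=\{t\in(0,1):\widetilde\rho(t)\not\equiv0\}$. We construct solutions of
\[
\p_t\rho_i+\D(\rho_iu)=\D R_i
\]
with $R_i\in L^1_{t,x}$ vanishing for a.e.\ $t\notin O$. Start with $\rho_1=\widetilde\rho$ and $R_1=\nabla\Delta^{-1}\p_t\widetilde\rho+\widetilde\rho u$.

Given $(\rho_i,R_i)$, pick $R\in\mathcal D$ supported in $O\times\TT^d$ with $\|R-R_i\|_{L^1_{t,x}}\le2^{-i}$. Pick $n_i\ge2^iN$ so that the closed $1/n_i$-neighborhood of $\Supp_tR$ lies in $O$. Take $(\theta_i,R')$ from the definition of $V(R,n_i)$, and set
\[
\rho_{i+1}=\rho_i+\theta_i,\qquad R_{i+1}=R'+R_i-R .
\]
Then
\[
\|R_{i+1}\|_{L^1_{t,x}}\le2^{1-i},\qquad \|\theta_i\|_{Y_{n_i}}\le2^{-i}/N,\qquad \|\theta_iu\|_{L^1_{t,x}}\le M\|R_i\|_{L^1_{t,x}}+(M+1)2^{-i}.
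\]
Thus $\rho_i\to\rho$ in $Y$, with $\|\rho-\widetilde\rho\|_{Y_N}\le1/N$ and $\rho=0$ for $t\notin O$. The sequence $\rho_iu$ converges in $L^1_{t,x}$, and its limit is $\rho u$ by a.e.\ convergence. Each $\rho_i$ equals $\widetilde\rho$ at $t=0,1$. Passing to the limit against test functions in $C^\infty([0,1]\times\TT^d)$ shows that $\rho$ is a weak solution with these endpoint values. \qed

\section{Building blocks, perturbations, and the new defect field}\label{sec:blocks}

We prove Proposition~\ref{prop:main}. In setting (B) put $s=k=n$.

\subsection{Spatial building blocks}

\begin{lemma}\label{lem:blocks}
There is $M_0=M_0(d)$ with the following property. For all $\sigma\in\NN$ and $\ep'>0$ there are $\tau\in(0,1/d)$ and, for $j\le d$, smooth $\sigma^{-1}$-periodic $f_j:\TT^d\to\RR$ and $\Omega_j:\TT^d\to\RR^d$, independent of $x_j$, such that $\Phi_j=\D\Omega_j$ satisfies
\begin{gather}
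\textstyle\int f_j\Phi_j=1,\qquad \|f_j\Phi_j\|_1\le M_0,\label{eq:b1}\\
\|\Omega_j\|_1,\quad \|f_j\Omega_j\|_1,\quad \tau^{\frac1r-1}\|f_j\e_j\|_X,\quad \tau^{\frac1s}\|\Omega_j\|_{C^{k+1}}\ \le\ \ep'.\label{eq:b2}
\end{gather}
\end{lemma}

\begin{proof}
Let $A\ge1$ be large in terms of $\ep'$. We identify $\RR^{d-1}$ with $\e_j^\perp$.

\emph{Setting (A).} Fix $\Omega\in C_c^\infty((0,1)^{d-1};\RR^{d-1})$ such that $\phi=\D\Omega$ has $\int\phi^2=1$. For $\lambda\ge1$, extend periodically from $x_j'\in[0,\sigma^{-1}]^{d-1}$ the functions
\[
\Omega_j=A^{-1}\lambda^{d-1}\Omega(\sigma\lambda x_j'),\qquad f_j=A(\sigma\lambda)^{-1}\phi(\sigma\lambda x_j').
\]
Then $f_j\Phi_j\ge0$ has mean one, and
\[
\|\Omega_j\|_1\le C/A,\quad \|f_j\Omega_j\|_1\le C/\lambda,\quad \|f_j\|_{W^{1,q}}\le CA\lambda^{-\frac{d-1}q},\quad \|\Omega_j\|_{C^{k+1}}\le C_\sigma\lambda^{d+k}.
\]
Since \eqref{eq:range} fails, there is $\beta>s(d+k)$ with $\beta(1-\frac1r)<\frac{d-1}q$. Take $\tau=\lambda^{-\beta}$ and $\lambda$ large.

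\emph{Setting (B).} The mollifications of a non-Lipschitz shear are bounded in $X$ and have unbounded gradients. So there is a smooth $\sigma^{-1}$-periodic shear $f\e_j$ with $\|f\e_j\|_X\le\ep'/2$ and $\p_if(z)\ge A$ for some $i\ne j$ and some $z$. Let $h>0$ be the least number with $f(z+h\e_i)=f(z)$. Then $\p_if(z+h\e_i)\le0$. Hence
\[
f_j=f-f(\cdot+h\e_i)
\]
satisfies $\|f_j\e_j\|_X\le\ep'$ and $f_j(z)=0$, and $P=\nabla f_j(z)$ has $|P|\ge A$.

Let $\eta^a$ be the probability density on $\TT^d$ formed by equal multiples of a standard mollifier of radius $a$ in $x_j'$, centered at the points of $z_j'+\sigma^{-1}\mathbb Z^{d-1}$. Put $\Omega_j=-c|P|^{-2}P\eta^a$. As $a\to0$,
\[
\textstyle\int f_j\Phi_j=-\int\nabla f_j\cdot\Omega_j=c(1+o(1)),
\]
so we can normalize with $c\in(\frac12,2)$. For small $a$ we have $|f_j|\le2a|P|$ on $\Supp\eta^a$. Therefore $\|f_j\Phi_j\|_1\le C$, $\|f_j\Omega_j\|_1\le4a$ and $\|\Omega_j\|_1\le2/A$. Finally take $\tau$ small, which costs nothing since $r=1$.
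\end{proof}

\subsection{Density and velocity perturbations}
Fix $G\in C_c^\infty((0,1))$ with $\int G^2=1$. Let $g_j$ be the $\sigma^{-1}$-periodic function equal to $G(\sigma t/\tau-j+1)$ on $[0,\sigma^{-1}]$. The $g_j$ have disjoint supports, $\tau^{-1}g_j^2$ has mean one, $\|g_j\|_{L^p}\le C\tau^{1/p}$, and $\|g_j'\|_{L^1}\le C\sigma$. The function $H_j(t)=\int_0^t(\tau^{-1}g_j^2-1)$ is bounded by $\sigma^{-1}$.

Write $R=\sum_jR^j\e_j$, and define $\theta=\theta_p+\theta_o$ and $w$ by
\[
w=\tau^{-1}\sum_jg_jf_j\e_j,\qquad \theta_p=-\sum_jg_j\D(R^j\Omega_j),\qquad \theta_o=\sum_jH_j\,\p_jR^j .
\]
Below, $C_R$ is independent of $\sigma$ and $\ep'\le1$. By \eqref{eq:b2},
\[
\|w\|_U\le C_R\ep',\qquad \|\theta\|_{Y_n}\le C_R(\ep'+\sigma^{-1}).
\]

\subsection{The new defect field and its estimates}
The field $\Pi_j=\nabla\Delta^{-1}(f_j\Phi_j-1)$ is independent of $x_j$. By periodicity and \eqref{eq:b1}, $\|\Pi_j\|_1\le C\sigma^{-1}$. We have
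\begin{gather*}
\theta_pw=-\sum_j\tau^{-1}g_j^2\big(R^jf_j\Phi_j+f_j\nabla R^j\cdot\Omega_j\big)\e_j,\\
\D(R^jf_j\Phi_j\e_j)=\p_jR^j+\D\big(\p_jR^j\,\Pi_j-(\nabla R^j\cdot\Pi_j)\e_j\big).
\end{gather*}
The resulting terms $\tau^{-1}g_j^2\p_jR^j$, together with $\D R$, cancel against $\sum_jH_j'\p_jR^j$. Thus \eqref{eq:defect} holds with $u=w$ and
\[
R'=\theta_ow+\sum_j\Big[H_j\p_tR^j\,\e_j-\p_t(g_jR^j)\,\Omega_j-\tau^{-1}g_j^2\Big(\p_jR^j\,\Pi_j+\big(\nabla R^j\cdot(f_j\Omega_j-\Pi_j)\big)\e_j\Big)\Big].
\]
Hence $\|R'\|_{L^1_{t,x}}\le C_R(\sigma^{-1}+\sigma\ep')$.

The weight $\tau^{-1}g_j^2|f_j\Phi_j|$ is $\sigma^{-1}$-periodic in all variables and has mean at most $M_0$. On each period cell $|R^j|$ varies by at most $C_R\sigma^{-1}$. Therefore
\[
\|\theta w\|_{L^1_{t,x}}\le dM_0\|R\|_{L^1_{t,x}}+C_R(\sigma^{-1}+\ep').
\]
The support conditions are clear from the formulas. Choosing first $\sigma$ large and then $\ep'$ small proves Proposition~\ref{prop:main}. \qed

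\section{Uniqueness: reduction and the regularized flow}\label{sec:uniq}

Put $\alpha=\frac{d-1}{d+k}$. Theorem~\ref{thm:main}(1) follows from the next statement by linearity and H\"older's inequality in time.

\begin{theorem}\label{thm:uniq}
Let $1\le q\le\infty$ and let $u\in L^1_tW^{1,q}$ be divergence-free. Let $\rho$ be a weak solution with $\rho_0=0$ and $\rho(t)\in C^k$ for a.e.\ $t$. If
\[
\int_0^1\|\rho(t)\|_{C^k}^{\alpha/q}\,\|\nabla u(t)\|_q\,dt<\infty,
\]
then $\rho=0$.
\end{theorem}

In this section and the next, $c$ and $C$ depend only on $d$ and $k$. Let $\psi$ be as in Lemma~\ref{lem:taylor}, and fix $L\ge3$ with $L^d\ge4|B(0,1)|\,\|\psi\|_\infty$. Define
\[
F(t)=-\int_0^t\rho u\,dt',\qquad H=\int_0^1|\rho u|\,dt\in L^1(\TT^d).
\]
Call $t$ \emph{regular} if $\rho(t)=\D F(t)\in C^k$. Almost every time is regular, and so is $t=0$. Set
\[
\Lambda(t)=(100L)^{d+k}+\|\rho(t)\|_{C^k},\qquad \ell(t)=\Lambda(t)^{-1/(d+k)}\le\tfrac1{100L}.
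\]

\subsection{Reduction to a bound on the support}

\begin{proposition}\label{prop:supp}
There are $c_0,C_0>0$, depending only on $d$ and $k$, with the following property. Suppose $u=u^\flat+u^\sharp$, where $u^\flat\in L^1_tW^{1,\infty}$ and
\[
\|\nabla u^\flat(t)\|_\infty\le m(t),\qquad b(t):=\ell(t)^{1-d}\|\nabla u^\sharp(t)\|_1\in L^1(0,1).
\]
If $t_1<t_2$ are regular and $\int_{t_1}^{t_2}m\le c_0$, then
\[
|\{\rho(t_2)\ne0\}|\le|\{\rho(t_1)\ne0\}|+C_0\int_{t_1}^{t_2}b\,dt .
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:uniq}]
If $q=\infty$, take $u^\sharp=0$. Otherwise let $N\ge1$, and let $u^\flat(t)$ be the truncation of $u(t)$ from Lemma~\ref{lem:trunc} at the level
\[
\lambda(t)=N\Lambda(t)^{\alpha/q}\|\nabla u(t)\|_q .
\]
When this level is zero, take $u^\flat(t)=u(t)$. Then $m=C\lambda$ is integrable. Since $\ell^{1-d}=\Lambda^\alpha$,
\[
b\le C\Lambda^\alpha\lambda^{1-q}\int_{\{|\nabla u|>\lambda\}}|\nabla u|^q
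\le C\Lambda^{\alpha/q}\|\nabla u\|_q\cdot\frac{\int_{\{|\nabla u|>\lambda\}}|\nabla u|^q}{\|\nabla u\|_q^q}.
\]
By dominated convergence, $\int_0^1b\to0$ as $N\to\infty$.

Let $t$ be regular. Divide $[0,t]$ at regular times into intervals with $\int m\le c_0$, and sum the estimates of Proposition~\ref{prop:supp}. This gives $|\{\rho(t)\ne0\}|\le C_0\int_0^1b$, which is arbitrarily small.
\end{proof}

It remains to prove Proposition~\ref{prop:supp}. Put $I=[t_1,t_2]$. Let $\bar\rho$ be the bounded solution on $I$ with datum $\rho(t_1)$, and let $\xi=\rho-\bar\rho$. By Theorem~\ref{thm:DL}, it suffices to show that
\begin{equation}\label{eq:goal}
|\{\xi(t_2)\ne0\}|\le C\int_Ib .
\end{equation}

\subsection{The regularized flow}
Fix a large $\kappa$ and a small $\delta>0$. We will let $\delta\to0$ and then $\kappa\to\infty$. Choose $n=n(\delta)$ so that the set $\mathcal T$ of regular $t\in I$ with $\Lambda(t)\le n$ satisfies
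\begin{equation}\label{eq:tail}
\int_{I\setminus\mathcal T}\|\xi u\|_1\,dt\le\delta^2 .
\end{equation}
Let $\eta$ be a standard even mollifier supported in the unit ball. For $t\in\mathcal T$ define
\[
v=u^\flat+u^\sharp*\eta_{\delta\ell(t)},\qquad
g^\sharp(t,x)=\sum_{j\ge0,\ 2^j\ell(t)\le8}\ \fint_{B(x,2^j\delta\ell(t))}|\nabla u^\sharp|,\qquad g=C_1(m+g^\sharp).
\]
For $t\in I\setminus\mathcal T$ set $v,g^\sharp,g$ equal to zero. If $C_1=C_1(d)\ge1$ is large, then
\begin{align}
|v(t,x)-u(t)_{B(x,a)}|&\le a\,g(t,x) &&\text{for }t\in\mathcal T,\ \delta\ell(t)\le a\le2\delta,\label{eq:g1}\\
|v(t,x)-v(t,x')|&\le\big(g(t,x)+g(t,x')\big)|x-x'| &&\text{for }|x-x'|\le\delta.\label{eq:g2}
\end{align}
Indeed, \eqref{eq:g1} follows by summing the Poincar\'e inequality over dyadic balls. For $a=|x-x'|\ge\delta\ell$, \eqref{eq:g2} follows from \eqref{eq:g1} on $B(x,2a)$ and $B(x',a)$, and the Poincar\'e inequality on $B(x,2a)$. For smaller $a$, use that $|\nabla v|\le g(t,x)$ on $B(x,\delta\ell)$.

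Since $\ell$ is bounded below on $\mathcal T$, we have $v\in L^1(I;W^{1,\infty})$. Let $\Gamma_t$ be the flow of $v$ with $\Gamma_{t_2}=\mathrm{id}$. The \emph{strain}
\[
\Sigma_t(y)=\int_t^{t_2}g(t',\Gamma_{t'}(y))\,dt'
\]
is continuous in $(t,y)$. Let $\ep_0=\ep_0(d,k)\le\frac1{10}$ be the constant fixed in the proof of Lemma~\ref{lem:enc}, and put $c_0=\ep_0/(2C_1)$. By \eqref{eq:g2} and Gr\"onwall's inequality,
\begin{equation}\label{eq:sep}
\Sigma_t(y),\Sigma_t(y')\le2\ep_0\ \text{ and }\ |\Gamma_t(y)-\Gamma_t(y')|\le\tfrac\delta2\quad\Longrightarrow\quad |y-y'|\le2|\Gamma_t(y)-\Gamma_t(y')| .
\end{equation}

We say that $y$ has an \emph{encounter} at time $t\in\mathcal T$ if
\[
|\rho(t,x)|>\kappa\,\ell(t)^{-d}\quad\text{for some }x\in B(\Gamma_t(y),\ell(t)).
\]
The labels to be discarded form the open set $\mathcal B=S\cup E$, where
\[
S=\{y:\Sigma_{t_1}(y)>\ep_0\},\qquad E=\{y:\ y\text{ has an encounter}\}.
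\]

\section{The discarded trajectories and the test function}\label{sec:bad}

We measure $\mathcal B$ against the class $\mathcal M$ of nonnegative Borel measures $\mu$ on $\TT^d$ such that
\[
\mu(B(x,a))\le\delta^{d-1}a\qquad\text{for all }x\text{ and all }a\le\delta .
\]
Such measures also satisfy $\mu(B(x,a))\le Ca^d$ for $a\ge\delta$. By Fubini's theorem,
\begin{equation}\label{eq:trace}
\int\fint_{B(x,a)}|f|\ d\mu(x)\le C(\delta/a)^{d-1}\|f\|_1\qquad\text{for }a\le8\delta .
\end{equation}
For $\mu\in\mathcal M$, let $\mu_t$ be the image under $\Gamma_t$ of the restriction of $\mu$ to $\{\Sigma_t\le\ep_0\}$. By \eqref{eq:sep}, the part of this set that is mapped into a ball of radius $a\le\delta/4$ has diameter at most $4a$. Hence $c\mu_t\in\mathcal M$.

\subsection{Strained trajectories}

\begin{lemma}\label{lem:strain}
For $\mu\in\mathcal M$ we have $\mu(S)\le C\int_Ib$.
\end{lemma}

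\begin{proof}
Follow $y\in S$ backward from $t_2$ until its strain exceeds $\ep_0$. The term $C_1m$ contributes at most $\ep_0/2$ of this strain. Hence
\[
\frac{\ep_0}2\mu(S)\le C_1\int_I\int g^\sharp\,d\mu_t\,dt .
\]
By \eqref{eq:trace} and a geometric sum, $\int g^\sharp d\mu_t\le C\ell^{1-d}\|\nabla u^\sharp\|_1=Cb$.
\end{proof}

\subsection{Trajectories with an encounter}
The next lemma bounds the velocity of the fluid through a lump of mass.

\begin{lemma}\label{lem:drag}
Let $t\in\mathcal T$, and let $B$ be a ball of radius $a\in[\ell(t),\frac14]$ with $\int_B|\rho(t)|\ge1$. Then, at time $t$,
\[
|u_B|\le C\int_B\big(|\rho u|+\ell^{1-d}|\nabla u^\sharp|\big)+Cam .
\]
\end{lemma}

\begin{proof}
Let $Z=\{x\in B:|u|<|u_B|/2\}$. By \eqref{eq:sup}, $\int_Z|\rho|\le C|Z|\ell^{-d}\int_B|\rho|$. So if $|Z|\le c\ell^d$ with $c$ small, then $\int_{B\setminus Z}|\rho|\ge\frac12$, and $|u_B|\le4\int_B|\rho u|$.

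Suppose $|Z|>c\ell^d$. For a.e.\ $x\in B$ we have the standard bound
\[
|u(x)-u_B|\le2am+C\int_B|x-z|^{1-d}|\nabla u^\sharp(z)|\,dz .
\]
On $Z$ the left side is at least $|u_B|/2$. Average over $Z$ and use $\fint_Z|x-z|^{1-d}dx\le C|Z|^{\frac1d-1}\le C\ell^{1-d}$.
\end{proof}

\begin{lemma}\label{lem:enc}
For $\kappa$ large, independently of $\delta$, and for $\mu\in\mathcal M$,
\[
\mu(E\setminus S)\le C\delta^{d-1}\Big(\|H\|_1+\int_Ib\Big)+\omega(\kappa).
\]
Here $\omega$ depends only on $d,k,u,\|H\|_1$, and $\omega(\kappa)\to0$ as $\kappa\to\infty$.
\end{lemma}

\begin{proof}
For $y\in E\setminus S$, choose an encounter time $t_y$ such that $a_y=\ell(t_y)$ exceeds half the supremum of $\ell$ over all encounter times of $y$. Let $x_y$ be a corresponding point, and put
\[
f_y(t)=\Big|\int F(t,z)\cdot\nabla_z\Big[\psi\Big(\frac{z-x_y}{a_y}\Big)\Big]dz\Big| .
\]
At regular times, $f_y(t)=|\int\rho(t,z)\psi((z-x_y)/a_y)\,dz|$. So \eqref{eq:rep} gives $f_y(t_y)\ge\kappa/2$ for $\kappa$ large. By the definition of $F$,
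\begin{equation}\label{eq:cost}
\kappa a_y\le C\int_{B(x_y,a_y)}H,\qquad
a_y|f_y(t)-f_y(t_y)|\le C\int_{t_y}^t\int_{B(x_y,a_y)}|\rho u|\quad(t\ge t_y).
\end{equation}
Call $y$ \emph{small} if $a_y\le\delta/(4L)$, and \emph{large} otherwise.

\smallskip
\emph{Step 1: the cost of a small label.} Let $y$ be small and $B_y(t)=B(\Gamma_t(y),La_y)$. We claim that
\begin{equation}\label{eq:charge}
a_y\le C\int_{B_y(t_2)}H+C\int_I\int_{B_y(t)}\big(|\rho u|+\ell^{1-d}|\nabla u^\sharp|\big)\,dx\,dt .
\end{equation}
Let $J\subset I$ be the longest interval starting at $t_y$ on which $|\Gamma_t(y)-\Gamma_{t_y}(y)|\le a_y$. For $t\in J$,
\[
B(x_y,a_y)\subset B(\Gamma_t(y),3a_y)\subset B_y(t).
\]
If $t_2\in J$, the first bound in \eqref{eq:cost} gives \eqref{eq:charge}. If $f_y(t)\le\kappa/4$ for some $t\in J$, the second bound gives it.

In the remaining case,
\begin{equation}\label{eq:move}
a_y\le\int_{J\cap\mathcal T}|v(t,\Gamma_t(y))|\,dt,
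\end{equation}
and for each $t\in J\cap\mathcal T$,
\[
\int_{B(x_y,a_y)}|\rho(t)|>\frac{\kappa}{4\|\psi\|_\infty}\ge1 .
\]
By the choice of $L$, some point of $B(x_y,a_y)$ then has $|\rho(t)|>\kappa(La_y)^{-d}$. If $\ell(t)>La_y$, then $t$ would be an encounter time of $y$ with $\ell(t)>2a_y$, contrary to the choice of $t_y$. So $\ell(t)\le La_y$. Lemma~\ref{lem:drag} and \eqref{eq:g1} therefore apply on $B_y(t)$, and give
\[
|v(t,\Gamma_t(y))|\le C\int_{B_y(t)}\big(|\rho u|+\ell^{1-d}|\nabla u^\sharp|\big)+C_2a_y\,g(t,\Gamma_t(y)),
\]
where $C_2=C_2(d,k)$ does not involve $\ep_0$. Fix $\ep_0=\min\{\frac1{10},\frac1{2C_2}\}$. Since $y\notin S$, the last term contributes at most $a_y/2$ to \eqref{eq:move}. This proves \eqref{eq:charge}.

\smallskip
\emph{Step 2: summation over small labels.} By Vitali's lemma there are small labels $y_i$ such that the balls $B(y_i,2La_{y_i})$ are disjoint and the balls $B(y_i,10La_{y_i})$ cover all small labels.

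For each $t$, the balls $B_{y_i}(t)$ are disjoint. Otherwise $|\Gamma_t(y_i)-\Gamma_t(y_j)|<L(a_{y_i}+a_{y_j})\le\delta/2$ for some $i\ne j$, and \eqref{eq:sep} would give $|y_i-y_j|<2L(a_{y_i}+a_{y_j})$.

Summing \eqref{eq:charge}, we obtain $\sum_ia_{y_i}\le C(\|H\|_1+\int_Ib)$. The covering balls have total $\mu$-measure at most $C\delta^{d-1}\sum_ia_{y_i}$. This is the first term in the lemma.

\smallskip
\emph{Step 3: a fixed obstacle for large labels.} Put $a=\delta/(2L)$, and write $l(Q)$ for the side of a cube $Q$. For large $y$, cover $B(x_y,a_y)$ by at most $2^d$ dyadic cubes that meet it and have side in $[2a_y,4a_y)$. By \eqref{eq:cost}, one of them satisfies
\begin{equation}\label{eq:cube}
l(Q)\ge a,\qquad \int_QH\ge c_1\kappa\,l(Q),
\end{equation}
with $c_1=c_1(d,k)>0$. Moreover $\Gamma_{t_y}(y)\in3Q$.

Let $Q_i$ be the finitely many maximal dyadic cubes satisfying \eqref{eq:cube}, and let $l_i=l(Q_i)$. Then
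\begin{equation}\label{eq:pack}
\sum_il_i\le\frac{C\|H\|_1}\kappa,\qquad \sum_{Q_i\subset Q}l_i\le l(Q)\quad\text{for every dyadic }Q .
\end{equation}
The second bound holds because a cube that strictly contains some $Q_i$ violates the integral condition in \eqref{eq:cube}. We take $\kappa$ so large that $\sum_il_i\le\frac1{100}$.

Set $h=\sum_il_i^{-1}\mathbf 1_{7Q_i}$. Then $\|h\|_1\le C\|H\|_1/\kappa$, and
\[
\int_{B(x,a')}h\le C(a')^{d-1}\qquad\text{for every ball}.
\]
Indeed, for each dyadic side $l>a'$, boundedly many of the cubes $7Q_i$ meet the ball, and they contribute $C(a')^d/l$. The cubes with $l_i\le a'$ contribute at most $C(a')^{d-2}\sum l_i\le C(a')^{d-1}$, by \eqref{eq:pack}. Lemma~\ref{lem:MZ}, applied to $(|u|-\sqrt\kappa)_+$, now gives
\begin{equation}\label{eq:hu}
\int_I\int h|u|\le\frac{C\|H\|_1}{\sqrt\kappa}+C\big\|(|u|-\sqrt\kappa)_+\big\|_{L^1_tW^{1,1}} .
\end{equation}
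The right side tends to zero as $\kappa\to\infty$.

\smallskip
\emph{Step 4: few trajectories reach the obstacle.} Let
\[
\chi(x)=\max_i\big(1-l_i^{-1}\operatorname{dist}(x,3Q_i)\big)_+ .
\]
Its local Lipschitz constant is at most $h_0=\max_il_i^{-1}\mathbf 1_{\overline{5Q_i}}$. We have $h_0\le1/a$, and $h_0(x)\le h$ on $B(x,a)$. Since $\delta\ell\le a$, \eqref{eq:g1} gives
\[
h_0(x)|v(t,x)|\le\fint_{B(x,a)}h|u|+g(t,x).
\]
If $y$ is large and $y\notin\bigcup_i5Q_i$, then $\chi(\Gamma_{t_2}(y))=0$ and $\chi(\Gamma_{t_y}(y))=1$. Since $y\notin S$, it follows that
\[
1\le\int_I\fint_{B(\Gamma_t(y),a)}h|u|\,dt+\ep_0 .
\]
Integrate over the labels outside $S$ that satisfy this inequality, and apply \eqref{eq:trace} to $\mu_t$. The large labels are thus contained in a set of $\mu$-measure at most
\[
C\sum_il_i^d+C\int_I\int h|u| .
\]
By \eqref{eq:pack} and \eqref{eq:hu}, this is at most $\omega(\kappa)$.
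\end{proof}

\subsection{The test function}

\begin{lemma}\label{lem:flat}
There is a measurable set $A\subset\TT^d$ with $|A|\le C\sup_{\mu\in\mathcal M}\mu(\mathcal B)$ and the following property. For each $\phi\in C^1(\TT^d;[0,1])$ there is a $\delta^{-1}$-Lipschitz function $\varphi$, locally constant on $\mathcal B$, such that
\begin{equation}\label{eq:approx}
0\le\phi-\varphi\le\phi\mathbf 1_A+2\delta\|\nabla\phi\|_\infty .
\end{equation}
\end{lemma}

\begin{proof}
Let $A$ be the open set of points $x$ for which $\{a\in(0,2\delta):\p B(x,a)\cap\mathcal B\ne\emptyset\}$ has measure greater than $\delta$. Take a maximal $5\delta$-separated subset $x_1,\dots,x_N$ of $A$, so that $|A|\le CN\delta^d$.

Since $\mathcal B$ is open, we can select a point of $\p B(x_i,a)\cap\mathcal B$ as a Borel function of the radius $a$, whenever such a point exists. Let $\mu_i$ be the image of Lebesgue measure on these radii. Then $\mu_i(\mathcal B)>\delta$, and $\mu_i(B(z,a))\le2a$ for all balls. A ball of radius $\delta$ meets boundedly many $B(x_i,2\delta)$. So $\mu=c\delta^{d-1}\sum_i\mu_i$ belongs to $\mathcal M$, and $\mu(\mathcal B)\ge cN\delta^d$. This proves the bound on $|A|$.

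Let $D(x,x')$ be the infimum of $\int\mathbf 1_{\TT^d\setminus\mathcal B}(\gamma)|\gamma'|$ over Lipschitz curves $\gamma$ from $x$ to $x'$. Define
\[
\varphi(x)=\inf_{x'}\big(\phi(x')+\delta^{-1}D(x,x')\big).
\]
Then $0\le\varphi\le\phi$, and $\varphi$ is $\delta^{-1}$-Lipschitz and locally constant on $\mathcal B$. Suppose $x\notin A$ and $|x-x'|\ge2\delta$. Every curve from $x$ to $x'$ crosses all spheres $\p B(x,a)$ with $a<2\delta$, and those that miss $\mathcal B$ have radii of total measure at least $\delta$. So $D(x,x')\ge\delta$. Hence $\varphi(x)\ge\inf_{B(x,2\delta)}\phi$ for $x\notin A$, which proves \eqref{eq:approx}.
\end{proof}

\subsection{Conclusion of the proof of Proposition \ref{prop:supp}}
Fix $\phi\in C^1(\TT^d;[0,1])$, take $\varphi$ from Lemma~\ref{lem:flat}, and put $\varphi_t=\varphi\circ\Gamma_t^{-1}$. This function solves $\p_t\varphi_t+v\cdot\nabla\varphi_t=0$.

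Its gradient vanishes on $\Gamma_t(\mathcal B)$. If $y\notin\mathcal B$, then $\Sigma_t\le2\ep_0$ near $y$, so \eqref{eq:sep} bounds the local Lipschitz constant of $\Gamma_t^{-1}$ at $\Gamma_t(y)$ by $2$. Therefore
\[
|\nabla\varphi_t|\le2/\delta\ \text{ a.e.},\qquad \nabla\varphi_t=0\ \text{ on }\{|\rho(t)|>\kappa\ell(t)^{-d}\}\ \text{ for }t\in\mathcal T .
\]
Mollify the equation for $\xi$ in space and test it with $\varphi_t$. The mollification can be removed because $\xi u\in L^1_{t,x}$, and because $\xi$ is bounded on $\mathcal T\times\TT^d$ while $v=0$ at other times. Since $\xi(t_1)=0$, we obtain
\[
\int\xi(t_2)\varphi=\int_I\int\xi\,(u-v)\cdot\nabla\varphi_t .
\]
With \eqref{eq:tail}, this gives
\[
\Big|\int\xi(t_2)\varphi\Big|\le2\delta+2\big(\kappa+\|\bar\rho\|_{L^\infty}\big)\int_I\ell^{1-d}\,\frac{\|u^\sharp-u^\sharp*\eta_{\delta\ell}\|_1}{\delta\ell}\,dt .
\]
The integrand is at most $b$. It tends to zero for a.e.\ $t$ as $\delta\to0$, because $\|f-f*\eta_a\|_1=o(a)$ for $f\in W^{1,1}$ and even $\eta$. Hence $\int\xi(t_2)\varphi\to0$.

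The sets $A$ depend on $\delta$ but not on $\phi$. Let $\zeta$ be a weak-$*$ limit of $\mathbf 1_A$ along a sequence $\delta\to0$. By \eqref{eq:approx},
\[
\Big|\int\xi(t_2)\phi\Big|\le\int\zeta\,|\xi(t_2)|\,\phi\qquad\text{for all }\phi\in C^1(\TT^d;[0,1]).
\]
Thus $|\xi(t_2)|\le\zeta|\xi(t_2)|$ a.e., so $\zeta=1$ a.e.\ on $\{\xi(t_2)\ne0\}$. Lemmas~\ref{lem:strain}, \ref{lem:enc} and~\ref{lem:flat} give
\[
|\{\xi(t_2)\ne0\}|\le\int\zeta\le C\int_Ib+C\omega(\kappa).
\]
Letting $\kappa\to\infty$ proves \eqref{eq:goal}. This completes the proof of Theorem~\ref{thm:main}. \qed

\section{Extension to transport-diffusion equations}\label{sec:diff}

In \cite{CL} a field is constructed for each diffusion operator. The typical field works for all of the following equations at once.

\begin{theorem}
Let $X$ be as in Theorem~\ref{thm:X} and $Y=\bigcap_nL^n_tC^n$. The typical $u\in L^1_tX$ has the following property. For every continuous map $\mathcal F:Y\to L^1_{t,x}$ and every smooth $\widetilde\rho$ with time-independent mean, every $Y$-neighborhood of $\widetilde\rho$ contains a weak solution of
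\[
\p_t\rho+u\cdot\nabla\rho=\D\mathcal F(\rho),\qquad \rho(0)=\widetilde\rho(0),\quad \rho(1)=\widetilde\rho(1).
\]
\end{theorem}

This covers $\mathcal F(\rho)=\pm\nabla\Delta^m\rho$ and every polynomial in $\rho$ and its spatial derivatives.

\begin{proof}
Let $u\in V$, and repeat the iteration of Section~\ref{sec:iter} with $O=(0,1)$. Subtract $\mathcal F(\widetilde\rho)$ from $R_1$, and add $\mathcal F(\rho_i)-\mathcal F(\rho_i+\theta_i)$ to $R_{i+1}$. By continuity of $\mathcal F$ at $\rho_i$, this term has norm at most $2^{-i}$ once $n_i$ is large. The iteration converges as before, and $\mathcal F(\rho_i)\to\mathcal F(\rho)$.
\end{proof}

\appendix
\section{Standard tools}\label{sec:tools}

\begin{lemma}\label{lem:taylor}
There is $\psi\in C_c^\infty(B(0,1))$, depending only on $d$ and $k$, with the following property. If $0<\ell\le\frac14$ and $\|f\|_{C^k}\le\ell^{-d-k}$, then
\begin{gather}
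\Big|\ell^df(x)-\int f(z)\,\psi\Big(\frac{z-x}\ell\Big)dz\Big|\le C,\label{eq:rep}\\
\sup_B|f|\le C\ell^{-d}\Big(1+\int_B|f|\Big)\quad\text{for every ball $B$ of radius in }[\ell,\tfrac14].\label{eq:sup}
\end{gather}
\end{lemma}

\begin{proof}
On a ball of radius $\ell$, $f$ differs from its Taylor polynomial at the center by at most $C\ell^{-d}$. Choose $\psi$ with integral one and vanishing moments of orders $1,\dots,\lfloor k\rfloor$. This gives \eqref{eq:rep}. The equivalence of norms on polynomials of degree at most $k$ gives \eqref{eq:sup} for balls of radius $\ell$. Any larger ball is a union of such balls.
\end{proof}

\begin{lemma}[Lipschitz truncation, cf.\ \cite{AF}]\label{lem:trunc}
For $f\in W^{1,1}(\TT^d)$ and $\lambda>0$ there is $f^\lambda$, with the same mean as $f$, such that
\[
\|\nabla f^\lambda\|_\infty\le C\lambda,\qquad \|\nabla(f-f^\lambda)\|_1\le C\int_{\{|\nabla f|>\lambda\}}|\nabla f| .
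\]
\end{lemma}

\begin{proof}
Let $Z$ be the set where the maximal function of $|\nabla f|$ exceeds $2\lambda$. Then $\lambda|Z|\le C\int_{\{|\nabla f|>\lambda\}}|\nabla f|$, and $f$ is $C\lambda$-Lipschitz outside $Z$, up to a null set. Extend it by McShane's formula, taken with an essential infimum, and adjust the mean. If $Z$ has full measure, take a constant instead. The gradients agree a.e.\ outside $Z$, which gives the second bound. This formula also preserves measurable dependence on a parameter.
\end{proof}

\begin{lemma}[Meyers--Ziemer \cite{MZ}]\label{lem:MZ}
If $h\ge0$ and $\int_{B(x,a)}h\le a^{d-1}$ for all balls, then $\int h|f|\le C\|f\|_{W^{1,1}}$ for all $f\in W^{1,1}(\TT^d)$.
\end{lemma}

\end{document}
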